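# Efficient Adversarial Bandit Convex Optimization with $d^{3/2}\sqrt T$ Regret

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study online minimization of adversarially chosen convex losses over a convex body in $\mathbb R^d$. The body is given by a membership oracle, and each loss is observed through a single noisy value. We give an algorithm with regret $\widetilde O(d^{3/2}\sqrt T)$ over $T$ rounds. After polynomial-time preprocessing, each round uses $\widetilde O(1)$ membership queries and $\widetilde O(d^2)$ arithmetic operations. This improves the $\widetilde O(d^{7/2}\sqrt T)$ bound known for polynomial-time algorithms, and matches the best bound known with unlimited computation.

## 1 Introduction

Bandit convex optimization is the online form of optimization with an evaluation oracle. In each of $T$ rounds an adversary picks a convex loss on a convex body $K\subset\mathbb R^d$, and a learner picks a point of $K$ and sees only the loss of that point. The learner's *regret* is its total loss minus that of the best fixed point. A central question is how small the regret of an efficient learner can be.

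The first algorithms had regret of order $T^{3/4}$ [5, 12]. Bubeck and Eldan [3] showed that $\mathrm{poly}(d)\sqrt T$ is possible up to logarithms. Bubeck, Eldan and Lee [4] obtained $\widetilde O(d^{10.5}\sqrt T)$ in polynomial time and conjectured that the right rate is $d^{3/2}\sqrt T$. Without a restriction on computation, Lattimore [13] proved $\widetilde O(d^{5/2}\sqrt T)$, and Bakhtiari, Jamieson, Lattimore and Ratliff [1] recently proved $\widetilde O(d^{3/2}\sqrt T)$. We know of no polynomial-time implementation of either result. The best polynomial-time bound we know is the $\widetilde O(d^{7/2}\sqrt T)$ of Fokkema, van der Hoeven, Lattimore and Mayo [6]; see also [14, 18].

Our main result is that $d^{3/2}\sqrt T$ is attainable in polynomial time, with each round costing about as much as a rank-one matrix update. The algorithm is analyzed in Theorem 10.

**Theorem 1.** *Let $K\subset\mathbb R^d$ be a convex body given by a membership oracle, a point $x_0$ and numbers $0<r_0<R_0$ with $B(x_0,r_0)\subseteq K\subseteq B(x_0,R_0)$. For $T\ge2$ and $0<\delta\le1/2$ there is a randomized learner such that, against any adaptive adversary with losses in $[0,1]$, with probability at least $1-\delta$,*
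$$\mathrm{Reg}_T\le d^{3/2}\sqrt T\,\log^{O(1)}(dT/\delta).$$
*On the same event, preprocessing takes time polynomial in $d$, $\log(R_0/r_0)$ and $\log(1/\delta)$, and each round uses $O(\log(T/\delta))$ membership queries and $O(d^2+d\log(T/\delta))$ arithmetic operations.*

We start from the method of Lee, Sidford and Vempala [16] for optimizing with membership oracles. They use line search to turn a convex set into a Lipschitz convex function. They then observe that the Hessian of such a function is positive semidefinite and, by integration by parts, bounded on average [16, Lemma 9]. In Section 3 we deduce from these two properties that the *averaged* Hessian is stable under shifts. Consequently, curvature measured near the learner's current point bounds the loss from below at every distance. In Section 4 the learner spends only part of this curvature on its step size. The rest certifies that if the learner has drifted far, then its regret is negative and it can restart for free.

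The closest earlier work is [6]. It runs an online Newton step [7] on Gaussian estimates of the gradient and Hessian, following Lattimore and György [15], and extends the losses outside $K$ by a gauge, building on Mhammedi [17]. We take the estimates and the extension from these papers. Restarting on negative regret goes back to [4, 8]. To make restarts safe, [6] maintains a shrinking focus region and adds negative bonuses to the losses. Our new ingredient is a restart test that needs neither, together with the proof that it controls all comparators (Lemmas 8 and 9). We also avoid projections onto $K$.

Section 5 completes the proof of Theorem 1 and gives a consequence for noisy optimization. We do not prove a matching lower bound. Rajaraman and Han [18] prove a lower bound of $d^{4/3}\sqrt T$ up to logarithms.

## 2 Preliminaries

We write $|x|$ for the Euclidean norm, $\|x\|_P^2=x^\top Px$, and $Z$ for a standard Gaussian vector. The gauge of a convex body $K$ with $0$ in its interior is $\pi_K(x)=\min\{s\ge0:x\in sK\}$. We count real arithmetic operations, with square roots and scalar Gaussian samples at unit cost.

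### 2.1 The Bandit Problem

In round $t$ the adversary chooses a convex $f_t:K\to[0,1]$, which may depend on everything that happened in earlier rounds. The learner then draws fresh randomness, plays $A_t\in K$ and observes $y_t=f_t(A_t)+\xi_t$. Given all that precedes it, $\xi_t$ has mean zero and is 1-subgaussian. The regret is
$$\mathrm{Reg}_T=\sup_{x\in K}\sum_{t=1}^T\big(f_t(A_t)-f_t(x)\big).$$
We write $\mathbb E_t$ for expectation given the earlier rounds and $f_t$.

### 2.2 Normalization and Parameters

Until Section 5 we assume that $0$ is interior to $K$ and that
$$\mathbb E\,\pi_K(Z)\le1,\qquad K\subseteq B(0,D),\qquad D\ge d.\tag{2.1}$$
For a large absolute constant $C_0$, put
$$L=C_0\log\frac T\delta,\quad R=DL^3,\quad \Gamma=RL^4\sqrt{dT},\quad \eta=\frac{R^2}{\Gamma},\quad \lambda=\frac1{RL},\quad \varepsilon=\frac\Gamma T.$$
We will bound the regret by $2\Gamma$. This is trivial if $\varepsilon>1/2$, so we assume $\varepsilon\le1/2$. Then all the parameters and their reciprocals are at most $T^{O(1)}$.

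Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute and do not depend on $C_0$. A quantity is *negligible* if it is at most $T^{O(1)}e^{-\Omega(L)}$. By taking $C_0$ large, we make $L$ exceed any fixed constant and make each negligible quantity smaller than any fixed power of $\delta/T$.

## 3 From Membership to Curvature

We first use the membership oracle to replace each loss by a Lipschitz convex function on $\mathbb R^d$. We then bound such a function from below in terms of its averaged derivatives.

### 3.1 Extending a Loss

Let $K_\varepsilon=(1-\varepsilon)K$, let $p$ be its gauge, and put
$$m(x)=\max\{1,p(x)\},\qquad v(x)=\frac{m(x)-1}{\varepsilon}.$$
By (2.1), $\mathbb E\,p(Z)\le2$. The gauge $p$ is a maximum of linear functions $a\cdot x$, and each of them satisfies $|a|/\sqrt{2\pi}=\mathbb E(a\cdot Z)_+\le2$. Hence $p$ is 6-Lipschitz. For $|x|\le T^{O(1)}$, bisection with $O(L)$ membership queries finds a number in $[m(x),m(x)+e^{-L}]$.

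The following extension is essentially that of [6].

**Lemma 2.** *Let $f:K\to[0,1]$ be convex. For $\tau\ge m(x)$ put $\Phi(x,\tau)=\tau f(x/\tau)+(\tau-1)/\varepsilon$, and let $F(x)=\Phi(x,m(x))$. Then $F$ is nonnegative, convex and $(12/\varepsilon)$-Lipschitz on $\mathbb R^d$, and $F=f$ on $K_\varepsilon$. Moreover,*
$$0\le\Phi(x,\tau)-F(x)\le2(\tau-m(x))/\varepsilon.$$

*Proof.* Let $m(x)\le\tau\le\tau'$, $z=x/\tau$ and $z'=x/\tau'$. The function $s\mapsto f(sz)$ is convex on $[0,1/(1-\varepsilon)]$ with values in $[0,1]$, so its slopes on $[0,1]$ are at most $1/\varepsilon$. Thus $f(z)-f(z')\le(1-\tau/\tau')/\varepsilon$. Convexity between $0$ and $z$ gives $\tau'f(z')\le\tau f(z)+\tau'-\tau$. Together these imply
$$0\le\Phi(x,\tau')-\Phi(x,\tau)\le2(\tau'-\tau)/\varepsilon.$$
In particular $F(x)=\min_{\tau\ge m(x)}\Phi(x,\tau)$. The perspective of a convex function is jointly convex, so $F$ is convex. Finally, $0\le F(x)\le2(1+6|x|)/\varepsilon$, and a convex function with this growth is $(12/\varepsilon)$-Lipschitz. ∎

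The extension of $f=0$ is $v$.

### 3.2 Curvature of a Lipschitz Convex Function

Let $F$ be convex and Lipschitz, let $X\sim N(\mu,P^{-1})$, and put $u=P(X-\mu)$. The *averaged gradient* $g$ and *averaged Hessian* $H$ are the first two derivatives of $\mathbb EF(X)$ with respect to $\mu$. Differentiating the density gives
$$g=\mathbb E[F(X)u],\qquad H=\mathbb E[F(X)(uu^\top-P)].\tag{3.1}$$
Convexity and one integration by parts give, for every vector $w$,
$$0\le w^\top Hw=\mathbb E[(w\cdot\nabla F(X))(w\cdot u)]\le\mathrm{Lip}(F)\,|w|\,\|w\|_P.\tag{3.2}$$
This is the Gaussian form of the average Hessian bound in [16]. Positivity lets us turn it into a comparison between nearby points, by the argument behind Wang's Harnack inequality [19]. Related stability estimates appear in [14, 15].

**Lemma 3.** *Let $F$ be convex and $M$-Lipschitz, and let $h(y)=\mathbb EF(y+Z)$. If $|y-y'|\le L^{-1/2}$, then*
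$$\nabla^2h(y)\preceq5\big(\nabla^2h(y')+Me^{-L}I\big).$$

*Proof.* Fix a unit vector $w$ and put $q(y)=w^\top\nabla^2h(y)w$. By (3.2), $0\le q\le M$. Also $q(y)=\int\phi(z-y)\,\nu(dz)$, where $\phi$ is the standard Gaussian density and $\nu=\partial_w^2F$ is a nonnegative measure. With $y''=y+(L-1)(y-y')$ we have
$$\phi(z-y)=\phi(z-y')^{1-1/L}\,\phi(z-y'')^{1/L}\,e^{(L-1)|y-y'|^2/2}.$$
Hölder's inequality gives $q(y)\le e^{1/2}q(y')^{1-1/L}M^{1/L}\le e^{3/2}\max\{q(y'),Me^{-L}\}$. ∎

**Lemma 4.** *Let $F$ be convex and $M$-Lipschitz with respect to $\|\cdot\|_P$, and let $X,g,H$ be as above. For every $x$, with $\theta=x-\mu$, and every $\varrho\ge\max\{\|\theta\|_P,2\}$,*
$$\mathbb EF(X)-F(x)\le-g\cdot\theta-\frac{\theta^\top H\theta}{10\varrho\sqrt L}+5\,\mathrm{Tr}(P^{-1}H)+(\varrho+5d)Me^{-L}.$$

*Proof.* After an affine change of variables, $\mu=0$ and $P=I$. Put $a=1/(\varrho\sqrt L)\le1/2$ and $y=a\theta$, so that $|y|\le L^{-1/2}$. Average the tangent inequality for $F$ at $y+Z$ and integrate by parts:
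$$F(\theta)\ge\mathbb E\big[F(y+Z)+\nabla F(y+Z)\cdot(\theta-y-Z)\big]=h(y)+(1-a)\nabla h(y)\cdot\theta-\Delta h(y).$$
Convexity gives $h(y)\ge h(0)+a\,g\cdot\theta$. Lemma 3 gives $\Delta h(y)\le5\,\mathrm{Tr}H+5dMe^{-L}$, and also
$$\nabla h(y)\cdot\theta=g\cdot\theta+\int_0^a\theta^\top\nabla^2h(s\theta)\,\theta\,ds\ge g\cdot\theta+\frac a5\theta^\top H\theta-a\varrho^2Me^{-L}.$$
Substitute these three bounds and use $1/2\le1-a\le1$. ∎

## 4 From Curvature to Regret

Algorithm 1 plays one round and estimates the averaged derivatives. When the center $\mu$ is far outside $K$, it ignores the observed loss and estimates the derivatives of $v$ instead.

> **Algorithm 1: $\mathtt{Probe}(\mu,P)$**
>
> 1. Draw $X\sim N(\mu,P^{-1})$. Find $\tau\in[m(X),m(X)+e^{-L}]$ by bisection. Play $A=X/\tau$ and observe $y$.
> 2. If $\mu\in2K_\varepsilon$ (an *inner* round), set $c=(\tau-1)/\varepsilon$ and $Y=\tau y+c$.
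>
>    Otherwise (an *outer* round), find $\tau'\in[m(\mu),m(\mu)+e^{-L}]$ by bisection, and set $c=1/(2\varepsilon)$ and $Y=(\tau-\tau')/\varepsilon$.
> 3. The round is *regular* if $\|X-\mu\|_P^2\le dL$, $c\le L/\varepsilon$ and $|Y|\le L^2+2Lc$. If it is not, set $Y=c=0$.
> 4. Let $u=P(X-\mu)$. **Output** $\hat g=Yu$, $\hat H=Y(uu^\top-P)$ and $c$.

Algorithm 2 takes unconstrained Newton steps. It also maintains a quadratic polynomial $Q$, which measures the distance to past centers in the metric of the curvature observed there.

> **Algorithm 2: $\mathtt{NewtonWithRestarts}$**
>
> Begin each *epoch* with $\mu=0$, $P=I$, $Q(x)=|x|^2$ and $C=0$. In each round:
>
> 1. $(\hat g,\hat H,c)\leftarrow\mathtt{Probe}(\mu,P)$.
> 2. $Q(x)\leftarrow Q(x)+\eta\lambda\,(x-\mu)^\top\hat H(x-\mu)$ and $P\leftarrow P+\eta\lambda\hat H$.
> 3. $\mu\leftarrow\mu-\eta P^{-1}\hat g$ and $C\leftarrow C+c$.
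> 4. If $Q(\mu)>R^2/49$ or $C>\Gamma$, begin a new epoch.

We number the rounds of an epoch $1,\dots,n$. The values $\mu_t,P_t,Q_t$ are those at the start of round $t$, and the index $n+1$ refers to the final values before any reset. Let $F_t$ be the extension of $f_t$ in an inner round, and let $F_t=v$ in an outer round. In both cases $F_t\le f_t$ on $K_\varepsilon$. Let $g_t,H_t$ be the averaged derivatives of $F_t$ under $N(\mu_t,P_t^{-1})$.

### 4.1 Accuracy of the Estimates

Put $V_t=L^2+2Lc_t$. Put $U_t=f_t(A_t)+c_t$ in a regular round and $U_t=0$ otherwise. Define
$$\ell_t(x)=\eta\sum_{s<t}\hat g_s\cdot(x-\mu_s).$$
We begin with facts that hold on every run.

**Lemma 5.** *In every epoch:*

*(a) $|Y_t|,U_t\le V_t\le b:=3L^2/\varepsilon$, and $\sum_tV_t^2\le3L^4T$.*

*(b) $\frac34P_t\preceq P_{t+1}\preceq\frac54P_t$, and $\sum_t\|\mu_{t+1}-\mu_t\|_{P_{t+1}}^2\le4R^2/L^3$.*

*(c) $\ell_t(x)+\frac12Q_t(x)=\frac12\|x-\mu_t\|_{P_t}^2-\omega_t$ for all $x$, where $0\le\omega_t\le2R^2/L^3$.*

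*Proof.* The first claim of (a) follows from Step 3 of Algorithm 1. The restart rule gives $\sum c_t\le\Gamma+L/\varepsilon\le2\Gamma$. Hence
$$\sum V_t^2\le2L^4T+8L^2\cdot\frac L\varepsilon\cdot2\Gamma\le3L^4T.$$

For (b), the eigenvalues of $\eta\lambda P_t^{-1/2}\hat H_tP_t^{-1/2}$ have absolute value at most $\eta\lambda bdL=3/(RL^6)\le1/4$. Therefore
$$\|\mu_{t+1}-\mu_t\|_{P_{t+1}}^2=\eta^2\|\hat g_t\|_{P_{t+1}^{-1}}^2\le\tfrac43\eta^2dL\,V_t^2.$$
Sum this using (a).

For (c), the quadratic $\Lambda_t=\ell_t+\frac12Q_t$ has Hessian $P_t$. Suppose it is minimized at $\mu_t$, as it is for $t=1$. Then $\Lambda_{t+1}(\mu_t)=\Lambda_t(\mu_t)$ and $\nabla\Lambda_{t+1}(\mu_t)=\eta\hat g_t$. So $\Lambda_{t+1}$ is minimized at $\mu_{t+1}$, and the minimum decreases by $\frac12\|\mu_{t+1}-\mu_t\|_{P_{t+1}}^2$. The first minimum is $0$, so (b) gives the claim. ∎

Call round $t$ *sound* if $\frac12I\preceq P_t\preceq2T^2I$ and $|\mu_t|\le R$. This is determined before the round is played.

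**Lemma 6.** *A sound round is regular except with negligible conditional probability. In a sound round, $|\mathbb E_t\hat g_t-g_t|$, $\|\mathbb E_t\hat H_t-H_t\|$ and the positive part of $\mathbb E_tU_t-\mathbb E_tF_t(X_t)$ are negligible.*

*Proof.* We drop the index $t$. Since $P^{-1}\preceq2I$, convexity gives $\mathbb E\,p(\pm(X-\mu))\le2\sqrt2$. As $p$ is 6-Lipschitz, Gaussian concentration shows that both $p(\pm(X-\mu))$ are at most $L/2$ except with negligible probability. The same holds for the bounds $\|X-\mu\|_P^2\le dL$ and $|y|\le L$. Given these bounds, $\tau\le L$ in an inner round and $|\tau-\tau'|\le L$ in an outer round. In either case the round is regular.

Let $Y^\circ$ be the value of $Y$ before Step 3. By Lemma 2, its conditional mean given $X$ is within $2e^{-L}/\varepsilon$ of $F(X)-a$. Here $a=0$ in an inner round and $a=(\tau'-1)/\varepsilon$ in an outer round, so $a$ does not depend on $X$. Both $u$ and $uu^\top-P$ have mean zero. By (3.1), the estimates formed with $Y^\circ$ therefore have negligible bias. Moments of $Y^\circ$ and $u$ of any fixed order are $T^{O(1)}$, so by Cauchy–Schwarz, Step 3 changes the bias negligibly.

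In an inner round, $U\le\Phi(X,\tau)\le F(X)+2e^{-L}/\varepsilon$. In an outer round,
$$U\le1+\frac1{2\varepsilon}\le\frac1\varepsilon\le v(\mu)\le\mathbb E\,v(X).\qquad∎$$

**Lemma 7.** *With probability at least $1-\delta$, the following holds for every epoch and every $t$ such that rounds $1,\dots,t$ of that epoch are sound. First,*
$$\sum_{s\le t}\big(f_s(A_s)+c_s\big)\le\sum_{s\le t}\mathbb E_sF_s(X_s)+O(\Gamma/L).\tag{4.1}$$
*Second, let $\sigma\in\{0,1\}$ and $|x|\le2R$, and suppose that $\theta_s=x-\sigma\mu_s$ satisfies $\|\theta_s\|_{P_s}\le3R$ for all $s\le t$. Then*
$$\Big|\sum_{s\le t}(\hat g_s-g_s)\cdot\theta_s\Big|+\lambda\Big|\sum_{s\le t}\theta_s^\top(\hat H_s-H_s)\theta_s\Big|=O(\Gamma/L).\tag{4.2}$$
*All sound rounds are regular on this event.*

*Proof.* Fix the time at which an epoch may start. We take a union bound over its $T$ possible values at the end. All sums run over the sound rounds of this epoch, and membership in that set is predictable. By Lemma 6, all these rounds are regular except with negligible probability.

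Since $e^{-z}\le1-z/2$ on $[0,1]$, the process $\exp\big(b^{-2}\sum_s(\frac12\mathbb E_sV_s^2-V_s^2)\big)$ is a supermartingale. We have $b^2L\le T$. Ville's maximal inequality and Lemma 5(a) then show that, with probability at least $1-e^{-L}$,
$$\sum_s\mathbb E_sV_s^2\le6L^4T+2b^2L\le8L^4T.\tag{4.3}$$

Take an $e^{-L}$-net of $B(0,2R)$ with at most $e^{2dL}$ points. Fix $\sigma$ and a net point $x$. Let $W_s$ be one of
$$U_s,\qquad \hat g_s\cdot\theta_s,\qquad \lambda\,\theta_s^\top\hat H_s\theta_s.$$
In the last two cases, replace $W_s$ by zero when $\|\theta_s\|_{P_s}>4R$. Write $Z_s=P_s^{1/2}(X_s-\mu_s)$ and $w_s=P_s^{1/2}\theta_s$. The last two expressions equal
$$Y_s\,(Z_s\cdot w_s)\qquad\text{and}\qquad\lambda Y_s\big((Z_s\cdot w_s)^2-|w_s|^2\big).$$
Because $Y_s=0$ unless $|Z_s|^2\le dL$, we always have $|W_s|\le16bRd\sqrt L$. Except with conditional probability $2e^{-L/2}$, we also have $|Z_s\cdot w_s|\le\sqrt L\,|w_s|$, and then $W_s^2=O(R^2LV_s^2)$. So (4.3) implies
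$$\sum_s\mathbb E_sW_s^2=O(R^2L^5T).$$

Let $\alpha=\sqrt d/(RL^2\sqrt T)$. Then $\alpha|W_s|\le48d\sqrt L/(RL^4)\le1$, so
$$\mathbb E_se^{\pm\alpha W_s}\le\exp\big(\pm\alpha\mathbb E_sW_s+\alpha^2\mathbb E_sW_s^2\big).$$
By Ville's inequality, except with probability $2e^{-3dL}$, all partial sums satisfy
$$\Big|\sum_s(W_s-\mathbb E_sW_s)\Big|\le\alpha\sum_s\mathbb E_sW_s^2+\frac{3dL}{\alpha}.$$
Given (4.3), the right side is $O(RL^3\sqrt{dT})=O(\Gamma/L)$. The union bound over all choices has negligible total probability.

Lemma 6 now gives (4.1), and gives (4.2) for net points with $4R$ in place of $3R$. In sound rounds $P_s,\hat g_s,g_s,\hat H_s,H_s$ all have norm $T^{O(1)}$. Moving $x$ to its nearest net point therefore changes $\|\theta_s\|_{P_s}$ and the sums negligibly. ∎

### 4.2 Regret within an Epoch

From now on we work on the event of Lemma 7. The noise-free counterparts of $P_t$, $\ell_t$ and $Q_t$ are
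$$\bar P_t=I+\eta\lambda\sum_{s<t}H_s,\qquad\bar\ell_t(x)=\eta\sum_{s<t}g_s\cdot(x-\mu_s),\qquad N_t(x)^2=|x|^2+\eta\lambda\sum_{s<t}\|x-\mu_s\|_{H_s}^2.$$
Since $H_s\succeq0$, both $\bar P_t$ and $N_t$ increase with $t$. Also, $N_t$ is the Euclidean norm of an affine map whose linear part has Gram matrix $\bar P_t$. So $N_t$ is convex, and
$$|N_t(x)-N_t(z)|\le\|x-z\|_{\bar P_t}\le N_t(x)+N_t(z).\tag{4.4}$$

The next lemma shows that one number, $N_{t+1}(x)$, controls the distance from $x$ to every earlier center.

**Lemma 8.** *In an epoch of $n$ rounds, for $1\le t\le n+1$,*
$$\tfrac12\bar P_t\preceq P_t\preceq\tfrac32\bar P_t,\qquad\|\bar P_t\|\le T^2,\qquad N_t(\mu_t)\le R/5.\tag{4.5}$$
*In particular every round is sound. For $s\le t\le n$ and every $x$,*
$$\|x-\mu_s\|_{P_s}\le\sqrt{3/2}\,\big(N_{t+1}(x)+R/5\big).\tag{4.6}$$
*If $t\le n$ and $N_{t+1}(x)\le2R$, then*
$$|Q_{t+1}(x)-N_{t+1}(x)^2|+|\ell_{t+1}(x)-\bar\ell_{t+1}(x)|=O(R^2/L).\tag{4.7}$$

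*Proof.* We use induction on $t$, with the additional claims that $\|\bar P_t\|^{1/2}\le(t+1)/2$ and that $N_t(\mu_t)\le R/6$ when $t\le n$. All claims about index $1$ are immediate.

Suppose the claims hold up to an index $t\le n$. Then rounds $1,\dots,t$ are sound. Inequality (4.6) follows from (4.4), (4.5) and $N_s\le N_{t+1}$. If $N_{t+1}(x)\le2R$, then $|x|\le2R$ and the right side of (4.6) is at most $3R$. So (4.2) with $\sigma=1$ gives (4.7), because $\eta\Gamma=R^2$.

Next let $\|x\|_{\bar P_{t+1}}=R$. Then $|x|\le R$ and $\|x\|_{P_s}\le3R$ for $s\le t$. So (4.2) with $\sigma=0$ gives $|x^\top(P_{t+1}-\bar P_{t+1})x|=O(R^2/L)$. This proves the first claim of (4.5) for $t+1$.

By (3.2) and Lemma 2, $\|H_t\|\le15\|\bar P_t\|^{1/2}/\varepsilon$. Since
$$\eta\lambda/\varepsilon=1/(L^9Rd),\tag{4.8}$$
the number $\|\bar P_t\|^{1/2}$ grows by at most $1/2$ in one round. This gives the norm bounds.

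Finally, $N_{t+1}(\mu_t)=N_t(\mu_t)\le R/6$. By Lemma 5(b), $\|\mu_{t+1}-\mu_t\|_{\bar P_{t+1}}^2\le8R^2/L^3\le(R/30)^2$. Hence $N_{t+1}(\mu_{t+1})\le R/5$ by (4.4). If the epoch continues, then $Q_{t+1}(\mu_{t+1})\le R^2/49$, and (4.7) improves the bound to $R/6$. ∎

We now bound the regret against every point of $K_\varepsilon$, including points too distant for (4.2) to apply.

**Lemma 9.** *For every round $t$ of an epoch and every $x\in K_\varepsilon$,*
$$\sum_{s\le t}\big(f_s(A_s)-f_s(x)\big)\le O(\Gamma/L)-\frac{N_{t+1}(\mu_{t+1})^2}{8\eta}-\sum_{s\le t}c_s.$$

*Proof.* Write $N,\bar\ell,\bar P,\mu$ for the objects with index $t+1$.

We first bound the trace term of Lemma 4. By (3.2) and (4.5), $H_s\preceq(17/\varepsilon)P_s\preceq(26/\varepsilon)\bar P_s$. So by (4.8), the matrix $E_s=\eta\lambda\bar P_s^{-1/2}H_s\bar P_s^{-1/2}$ satisfies $0\preceq E_s\preceq I$. Therefore $\mathrm{Tr}\,E_s\le2\log\det(I+E_s)$, and
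$$\eta\sum_{s\le t}\mathrm{Tr}(P_s^{-1}H_s)\le\frac4\lambda\log\det\bar P\le8dRL\log T=O(R^2/L).$$

Let $k=\max\{1,N(x)/R\}$, which is $T^{O(1)}$ by (4.4) and (4.5). By (4.6), we may apply Lemma 4 in every round $s\le t$ with $\varrho=2kR$ and $M=17/\varepsilon$. Its last term is negligible, and its curvature coefficient is $\lambda\sqrt L/(20k)\ge4\lambda/k$. Sum over $s$ and use $|x|^2\le R^2/L^6$ to get
$$\mathcal R:=\eta\sum_{s\le t}\big(\mathbb E_sF_s(X_s)-F_s(x)\big)\le-\bar\ell(x)-\frac4kN(x)^2+O(R^2/L).\tag{4.9}$$
On the other hand, Lemma 5(c) and (4.7) show that every $z$ with $N(z)\le2R$ satisfies
$$\Big|\bar\ell(z)+\tfrac12N(z)^2-\tfrac12\|z-\mu\|_{P_{t+1}}^2\Big|=O(R^2/L).\tag{4.10}$$

*Case 1: $k=1$.* Apply (4.10) with $z=x$. By (4.9) and (4.5),
$$\mathcal R\le-\tfrac72N(x)^2-\tfrac14\|x-\mu\|_{\bar P}^2+O(R^2/L).$$
By (4.4), $N(\mu)^2\le2N(x)^2+2\|x-\mu\|_{\bar P}^2$. Thus $\mathcal R\le-\frac18N(\mu)^2+O(R^2/L)$.

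*Case 2: $k>1$.* Let $z=\mu+(x-\mu)/k$. Convexity gives $N(z)\le N(x)/k+N(\mu)\le6R/5$. Applying (4.10) at $z$ and at $\mu$,
$$-\bar\ell(z)\le\tfrac{18}{25}R^2+O(R^2/L),\qquad\bar\ell(\mu)\le O(R^2/L).$$
Since $\bar\ell$ is affine,
$$-\bar\ell(x)=-k\bar\ell(z)+(k-1)\bar\ell(\mu)\le kR^2.$$
Now (4.9) gives $\mathcal R\le kR^2-4kR^2+O(R^2/L)\le-R^2\le-\frac18N(\mu)^2$.

In either case, divide by $\eta$, add (4.1), and use $F_s(x)\le f_s(x)$. ∎

**Theorem 10.** *Assume (2.1). With probability at least $1-\delta$, Algorithm 2 has*
$$\mathrm{Reg}_T\le2\Gamma=2D\sqrt{dT}\,L^7,$$
*and each round uses $O(L)$ membership queries and $O(d^2+dL)$ arithmetic operations.*

*Proof.* Consider an epoch that ends in a restart. Either $\sum c_s>\Gamma$, or $Q_{n+1}(\mu_{n+1})>R^2/49$. In the second case (4.7) gives $N_{n+1}(\mu_{n+1})^2\ge R^2/64$. In both cases Lemma 9 bounds the regret of the epoch against every point of $K_\varepsilon$ by
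$$O(\Gamma/L)-\Gamma/512\le0.$$
At most one epoch does not end in a restart, and its regret is at most $O(\Gamma/L)\le\Gamma$. For $x\in K$, convexity gives $f_t((1-\varepsilon)x)\le f_t(x)+\varepsilon$. So passing from $K_\varepsilon$ to $K$ adds at most $\varepsilon T=\Gamma$.

For the cost, store $P$, the coefficients of $Q$, and a matrix $S$ with $SS^\top=P^{-1}$. Draw $X=\mu+SZ$. With $a=\eta\lambda Y$, a factor for the updated $P^{-1}$ is
$$S\big((1-a)I+aZZ^\top\big)^{-1/2}.$$
The inverse square root is a linear combination of $I$ and $ZZ^\top$, so every update takes $O(d^2)$ operations. All rounds are sound and regular, so $|\mu|,|X|\le T^{O(1)}$. The bisections therefore use $O(L)$ queries, each at a scalar multiple of $X$ or $\mu$. ∎

## 5 Consequences for General Convex Bodies

It remains to arrange (2.1) with $D=\widetilde O(d)$. A body is *isotropic* if its uniform distribution has mean $0$ and covariance $I$. We use three known results.

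- An isotropic body contains $B(0,1)$ and is contained in $B(0,d+1)$ [10].
- There are absolute constants $C_1,\gamma$ such that every isotropic body $K$, symmetric or not, satisfies $\mathbb E\,\pi_K(Z)\le C_1\log^\gamma(d+1)$. This is the mean-gauge bound of Bizeul and Klartag [2].
- Given the data of Theorem 1, a randomized algorithm runs in time polynomial in $d$, $\log(R_0/r_0)$ and $\log(1/\delta)$ and, with probability $1-\delta$, finds an affine image of $K$ whose mean has norm at most $1/10$ and whose covariance lies between $I/2$ and $2I$ [9, 11].

*Proof of Theorem 1.* Run the rounding algorithm with failure probability $\delta/2$. Call the resulting body $K$ and its mean $z$. By the first result,
$$B(0,1/\sqrt2)\subseteq K-z\subseteq B(0,\sqrt2(d+1)).$$
As $|z|\le1/10$, it follows that $\frac12(K-z)\subseteq K\subseteq B(0,2(d+1))$. The covariance is at least $I/2$, so the second result and convexity of the gauge give $\mathbb E\,\pi_{K-z}(Z)\le\sqrt2\,C_1\log^\gamma(d+1)$. Hence
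$$\mathbb E\,\pi_K(Z)\le\kappa:=\max\{1,\,3C_1\log^\gamma(d+1)\}.$$
The body $\kappa K$ satisfies (2.1) with $D=2\kappa(d+1)$. Apply Theorem 10 to it with failure probability $\delta/2$.

Regret is invariant under affine maps. The queries of a round lie on two lines, so mapping them back to the original coordinates costs $O(d^2+dL)$ operations. ∎

Taking all the losses equal gives a bound for the problem of [16] with noisy function values.

**Corollary 11.** *Let $K$ be as in Theorem 1, and let $f:K\to[0,1]$ be convex and given by an evaluation oracle with 1-subgaussian noise. For $0<\epsilon<1$, with probability $1-\delta$ one can find $z\in K$ with $f(z)\le\inf_Kf+\epsilon$. After the preprocessing of Theorem 1, this uses $\widetilde O(d^3/\epsilon^2)$ evaluation and membership queries and $\widetilde O(d^5/\epsilon^2)$ arithmetic operations.*

*Proof.* Run the learner with $f_t=f$ for $T=\widetilde O(d^3/\epsilon^2)$ rounds and output the average $z$ of the points played. By convexity, $f(z)-\inf_Kf\le\mathrm{Reg}_T/T\le\epsilon$. ∎
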